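\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Embedded spectrum and Morse index]{Absence of embedded spectrum for one dimensional matrix Schr\"odinger operators of Morse index at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a short range matrix Schr\"odinger operator on the line has no embedded eigenvalue as soon as its energy has at most one negative direction. This covers ground states of nonlinear Schr\"odinger equations with external potentials and inhomogeneous nonlinearities, without any symmetry. The statement is optimal. It fails for Morse index two, even around an even, positive and decreasing profile, and it fails in every dimension $d\geq 2$, even for Morse index zero. Our argument also excludes nonzero embedded eigenvalues for all bounded traveling waves of a general class of gauge invariant equations, including derivative and quasilinear ones.
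\end{abstract}

\maketitle

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation linearized around a solitary wave}

Let $F=F(x,s)$ be real valued. The equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_t u+\partial_x^2u+F(x,|u|^2)u=0,\qquad (x,t)\in\R\times\R,
\end{equation}
allows for an external potential and for an inhomogeneous nonlinearity. It admits the standing wave $e^{i\mu t}Q(x)$ when the profile $Q:\R\to\C$ solves
\begin{equation}\label{profile}
Q''-\mu Q+F(x,|Q|^2)Q=0 .
\end{equation}
Writing $u=e^{i\mu t}(Q+\varphi)$ and keeping the terms of first order in $\varphi$, one finds $i\partial_t\varphi=L\varphi$, where
\begin{equation}\label{defL}
L\varphi=-\partial_x^2\varphi+\mu\varphi-V_1\varphi-V_2\bar\varphi ,
\end{equation}
with $V_1=F(x,|Q|^2)+\partial_sF(x,|Q|^2)|Q|^2$ and $V_2=\partial_sF(x,|Q|^2)Q^2$. The pair $(\varphi,\bar\varphi)$ is then annihilated by $i\partial_t+\cH$, where
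\begin{equation}\label{defH}
\cH=\begin{pmatrix}\partial_x^2-\mu&0\\0&-\partial_x^2+\mu\end{pmatrix}+V,
\qquad
V=\begin{pmatrix}V_1&V_2\\-\overline{V_2}&-V_1\end{pmatrix}.
\end{equation}

We study \eqref{defH} for \emph{arbitrary} bounded functions $V_1:\R\to\R$ and $V_2:\R\to\C$. The real linear operator $L$ is symmetric for the product $\Re\int\varphi\bar\psi$. Its \emph{Morse index} $n(L)$ is the largest dimension of a real subspace of $H^1$ on which its quadratic form is negative definite. If $V_2$ is real, then $L$ acts on real and imaginary parts by $L_\pm=-\partial_x^2+\mu-V_1\mp V_2$, and $n(L)=n(L_+)+n(L_-)$.

\subsection{The embedded spectrum of $\cH$}

The essential spectrum $\sigma_e(\cH)$ is the set of $\lambda\in\C$ for which $\cH-\lambda:H^2\to L^2$ is not Fredholm. It equals $(-\infty,-\mu]\cup[\mu,+\infty)$ if $\mu\geq0$ and $V$ decays. Unlike scalar operators, $\cH$ can have eigenvalues in this set even when $V$ is compactly supported \cite{KS}. Whether this can happen at a ground state is a question raised in \cite{CGNT,ES}.

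In dimension one, embedded eigenvalues were first excluded for critical and supercritical powers \cite{KS,Perelman}. Computer assisted results can be found in \cite{AS,MS}. The closest work to ours is that of Collot, Germain and Pacherie \cite{CGP}. They exclude embedded eigenvalues when $F=F(s)$ is $C^1$ and independent of $x$, $F(0)=0$, $\mu>0$, and $Q$ is even, positive and exponentially decaying, with $Q'<0$ on $(0,+\infty)$. Their proof inverts $L_-$ and $L_+$ on a half line by means of $Q$ and $Q'$, and propagates the sign of an eigenfunction from infinity. It therefore uses translation invariance and the reality of $Q$.

In higher dimensions, Li and Yang \cite{LY} treated the cubic ground state on $\R^3$. Kim \cite{Kim} excluded non-threshold embedded eigenvalues for all energy subcritical and critical powers, by a sign argument which uses the variational characterization of $Q$. These results also concern real profiles of translation invariant equations. For dark solitons, closely related Liouville theorems are known for the Gross--Pitaevskii equation \cite{BGS,GS,KM}, and for general nonlinearities near the speed of sound \cite{Berthoumieu}; see also \cite{HM}.

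We show that on the line the absence of embedded eigenvalues is a purely linear fact, for which a bound on the Morse index suffices.

\subsection{Main results}

Let $\cE_\lambda$ denote the kernel of $\cH-\lambda$ in $L^2(\R,\C^2)$.

\begin{thm}\label{main}
Let $\mu\geq0$, let $V$ be any bounded potential of the form \eqref{defH}, and assume that $n(L)\leq1$.
\begin{enumerate}
\item[(i)] If $\mu>0$ and $(1+|x|)V\in L^1$, then $\cE_\lambda=\{0\}$ for every $\lambda\in\sigma_e(\cH)$, thresholds included.
\item[(ii)] If $V$ is the sum of an integrable function and of a function of bounded variation tending to $0$ at $\pm\infty$, then $\cE_\lambda=\{0\}$ for every real $\lambda$ with $|\lambda|>\mu$.
\end{enumerate}
\end{thm}

Part (i) contains the theorem of \cite{CGP}: in that setting $L_-Q=L_+Q'=0$, so that $n(L_-)=0$ and $n(L_+)=1$ by Sturm's theorem. Part (ii) allows for long range potentials and for the zero mass case $\mu=0$.

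The decay assumptions are those of the scalar theory, and they are sharp in the scale of powers. Indeed, take $V_2=0$ and $\mu$ so large that $L>0$. A Wigner--von Neumann potential $V_1=O(|x|^{-1})$ gives an eigenvalue $\lambda>\mu$. The potential $V_1=-g''/g=O(x^{-2})$, with $g=(1+x^2)^{-1}$, gives the eigenvalue $\mu$.

Solutions of \eqref{profile} in $H^1$ are critical points of the action
\[
\mathcal S(u)=\frac12\int_\R\Big(|u'|^2+\mu|u|^2-\int_0^{|u|^2}F(x,s)\dd s\Big)\dd x,
\]
whose Hessian at $Q$ is $L$. If a critical point minimizes $\mathcal S$ locally on a hypersurface, then $L$ is nonnegative on the tangent hyperplane, so that $n(L)\leq 1$. This gives the following.

\begin{cor}\label{ground}
Let $\mu>0$ and let $Q\in H^1$ solve \eqref{profile}, with $\mathcal S$ of class $C^2$ near $Q$. Assume that $Q$ is a local minimizer of $\mathcal S$ on a $C^1$ hypersurface of $H^1$, such as a sphere of fixed mass or a Nehari manifold. If $V$ is bounded and $(1+|x|)V\in L^1$, then $\cH$ has no eigenvalue in $\sigma_e(\cH)$.
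\end{cor}

Our second result shows that neither the bound on the index nor the restriction on the dimension can be relaxed. In dimension $d$, the operators $L$ and $\cH$ are defined by replacing $\partial_x^2$ with $\Delta$.

\begin{thm}\label{sharp}
Let $\lambda\geq\mu>0$ be arbitrary.
\begin{enumerate}
\item[(i)] In dimension one, there are bounded, even, compactly supported functions $U,\gamma$ such that \eqref{profile}, with $F(x,s)=U(x)+\gamma(x)s$, has an even, positive, exponentially decaying solution $Q$, with $Q'<0$ on $(0,+\infty)$, for which $n(L)=2$ and $\cE_\lambda\neq\{0\}$.
\item[(ii)] In every dimension $d\geq2$, there are $V_1,V_2\in C_c^\infty(\R^d,\R)$ such that $L_+$ and $L_-$ are positive definite and $\lambda$ is an eigenvalue of $\cH$.
\end{enumerate}
\end{thm}

By (i), the hypotheses made on $Q$ in \cite{CGP} do not suffice once $F$ depends on $x$. The operators in (ii) are not claimed to be linearizations of a translation invariant equation.

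Our last result concerns traveling waves. Let $\Omega\subset\C$ be open and rotation invariant, and let $e\in C^\infty(\Omega\times\C,\R)$ satisfy $e(e^{i\theta}u,e^{i\theta}\xi)=e(u,\xi)$ for all $\theta\in\R$. Assume that the real Hessian $\nabla_\xi^2e$ is uniformly positive definite on $K\times\C$ for each compact $K\subset\Omega$. Consider
\begin{equation}\label{general}
i\partial_tu=-\partial_x\big(\nabla_\xi e(u,\partial_xu)\big)+\nabla_ue(u,\partial_xu).
\end{equation}
This class contains $i\partial_tu+\partial_x^2u+F_1(|u|^2)u+iF_2(|u|^2)\partial_xu=0$ for all smooth real $F_1,F_2$, as well as quasilinear equations. Let $e^{i\mu t}Q(x-ct)$ be a solution, with $\mu,c\in\R$. Linearizing in the frame of the wave gives an equation $i\partial_t\varphi=L\varphi$, and $\cH$ is again the complex linear operator which maps $(\varphi,\bar\varphi)$ to $(-L\varphi,\overline{L\varphi})$.

\begin{thm}\label{waves}
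Let $e^{i\mu t}Q(x-ct)$ be any traveling wave of \eqref{general} such that $Q(\R)$ is relatively compact in $\Omega$ and $Q'$ is bounded. Then $\cE_\lambda=\{0\}$ for every $\lambda\in\sigma_e(\cH)\setminus\{0\}$.
\end{thm}

No sign, symmetry, decay or stability is assumed. The theorem applies to bright and dark solitons, to fronts, and to algebraically decaying or sonic waves. The value $\lambda=0$ has to be left out: for a black soliton, $0\in\sigma_e(\cH)$ and $Q'$ gives an eigenfunction.

From \cite{CGP} we take the idea of propagating a positivity property from infinity with the help of solutions of $L\varphi=0$. When $V_2$ is complex, however, the system does not split and eigenfunctions have no sign. We consider instead the vector $w(x)\in\C^2$ of Wronskians of an eigenfunction with two such solutions, and the ellipse $\theta\mapsto\Re(e^{i\theta}w(x))$. We prove that this ellipse expands as $x$ moves inward from either end of the line, so that it keeps its orientation. When $n(L)\leq1$, the information coming from the two ends is contradictory.

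\subsection{Implications for the asymptotic stability of solitary waves}

The absence of embedded eigenvalues is one of the standard spectral conditions in the theory of asymptotic stability; see \cite{CG,CM}, and \cite{GangSigal} for equations with a potential. By Corollary~\ref{ground}, it holds automatically for one dimensional ground states in a short range potential of any size, sign or shape. Moreover, replacing $\mu$ by $\mu+k^2$ in \eqref{defL} cannot increase $n(L)$. Hence Theorem~\ref{main} also applies to each transverse Fourier mode of such a ground state, viewed as a solution in higher dimension. We make no claim about threshold resonances or about eigenvalues in the gap $(-\mu,\mu)$.

\section{Proof of Theorem \ref{main}}

\subsection{A more general statement}

Identify $\C$ with $\R^2$, so that multiplication by $i$ becomes
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Then $L$ is a matrix differential operator with real coefficients, and we let it act on functions $y:\R\to\C^2$. From now on, $i$ denotes the scalar in $\C^2$, and $y^*=\bar y^{\,T}$. The map $y\mapsto(y_1+iy_2,y_1-iy_2)$ conjugates $iJL$ to $\cH$. The eigenvalue equation is therefore
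\begin{equation}\label{eig}
Ly=i\lambda Jy .
\end{equation}

We treat all operators of the form
\begin{equation}\label{SL}
Ly=-(ay'+by)'+b^Ty'+Wy,
\end{equation}
where $a,b,W$ are bounded measurable real $2\times2$ matrices, $a$ and $W$ are symmetric, and $a$ is uniformly positive definite. The operator \eqref{defL} has $a=I$ and $b=0$. The index $n(L)$ refers to the restriction to $H^1(\R,\R^2)$ of
\[
q(y)=\int_\R\big((y')^*ay'+2\Re\,(y')^*by+y^*Wy\big)\dd x .
\]

In this section, $\lambda$ is real and nonzero. With $p=ay'+by$ and $Y=(y,p)$, equation \eqref{eig} is the first order system
\begin{equation}\label{system}
Y'=\cA Y,\qquad \cA=\begin{pmatrix}-\beta&\alpha\\ \gamma-i\lambda J&\beta^T\end{pmatrix},
\end{equation}
where $\alpha=a^{-1}$, $\beta=a^{-1}b$ and $\gamma=W-b^Ta^{-1}b$. Let $\cJ=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. Since $\cJ\cA$ is Hermitian, $Y_1^*\cJ Y_2$ is constant for any two solutions. In particular, the flux $\Im(y^*p)$ of a solution is constant.

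We say that the end $+\infty$ is \emph{open} if the solutions $y$ of \eqref{eig} that are square integrable near $+\infty$ form a space of dimension at most one. The same definition applies to $-\infty$.

\begin{thm}\label{core}
If \eqref{eig} has a nonzero solution in $L^2(\R,\C^2)$, with $\lambda\in\R\setminus\{0\}$, then $n(L)$ is at least the number of open ends.
\end{thm}

\subsection{Behavior near $x=\pm\infty$ of solutions}

\begin{lem}\label{local}
There is $C>0$ such that, for every solution of \eqref{eig} and every interval $I_0$ of length one,
\begin{align}
\sup_{I_0}|Y|^2&\leq C\int_{I_0}|y|^2,\label{loc1}\\
\sup_{I_0}|Y|^2&\leq C\int_{I_0}|y^*Jy|\qquad\text{if }\Im(y^*p)=0.\label{loc2}
\end{align}
\end{lem}

\begin{proof}
Suppose that one of the estimates fails. Translate a sequence of counterexamples to $[0,1]$ and normalize them by $\sup|Y|=1$. Along a subsequence, the solutions converge uniformly and the coefficients converge weakly-$*$ in $L^\infty$. The limit $Y\neq0$ solves a system of the form \eqref{system}, with $\alpha,\beta,\gamma$ real and bounded, and $\alpha$ symmetric and uniformly positive definite. If $y\equiv0$, the first equation gives $p\equiv0$, which is impossible. This proves \eqref{loc1}.

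In the case of \eqref{loc2}, the limit satisfies $\Im(y^*p)=0$ and $y^*Jy=2i\Im(y_1\bar y_2)=0$. On a subinterval where one component of $y$ does not vanish, we can thus write $y=f\xi$, with $f$ scalar and $\xi$ a real vector, both Lipschitz and nonvanishing. Since $p=\alpha^{-1}(y'+\beta y)$,
\[
0=\Im(y^*p)=\Im(\bar ff')\,\xi^T\alpha^{-1}\xi .
\]
Hence $f$ has constant argument, and we may assume that $y$ and $p$ are real on this subinterval. The imaginary part of the equation for $p$ then gives $\lambda Jy=0$, a contradiction.
\end{proof}

\begin{lem}\label{open}
Let $\cA_\infty$ be a constant matrix of the form \eqref{system} with exactly two eigenvalues on $i\R$, counted with multiplicity. The end $+\infty$ is open if one of the following holds near $+\infty$:
\begin{enumerate}
\item[(i)] $(1+|x|)(\cA-\cA_\infty)$ is integrable;
\item[(ii)] these two eigenvalues are distinct, and $\cA=\cA_\infty+\cA_1+\cA_2$, where $\cA_1$ has bounded variation and tends to $0$, and $\cA_2$ is integrable.
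\end{enumerate}
The same statement holds at $-\infty$.
\end{lem}

\begin{proof}
If $\cJ B$ is Hermitian, the spectrum of $B$ is invariant under $\nu\mapsto-\bar\nu$. So the two other eigenvalues of $\cA_\infty$ have opposite nonzero real parts. We first construct a solution $Y_0$ such that $|Y_0(x)|\to1$.

In case (i), let $\cA_\infty X=ikX$ with $k\in\R$ and $|X|=1$. Let $P$ be the spectral projection associated with the eigenvalue of negative real part. We have $|e^{-t\cA_\infty}(I-P)|\leq C(1+t)$ for $t\geq0$. Therefore, for $R$ large, the equation
\begin{align*}
Y_0(x)=e^{ikx}X&+\int_R^xe^{(x-t)\cA_\infty}P(\cA-\cA_\infty)Y_0\dd t\\
&-\int_x^{+\infty}e^{(x-t)\cA_\infty}(I-P)(\cA-\cA_\infty)Y_0\dd t
\end{align*}
is solved by contraction in $L^\infty(R,+\infty)$. Both integrals tend to $0$ as $x\to+\infty$.

In case (ii), we may assume that $\cJ\cA_1$ is Hermitian, by taking Hermitian parts. Mollifying $\cA_1$ changes it by an integrable function, so we may also assume that $\cA_1'\in L^1$. We use Levinson's theorem \cite[Ch.~3, Thm.~8.1]{CL} in the following form. Suppose that $\cA_\infty$ has simple eigenvalues, and let $\nu_j(x)$ be those of $\cA_\infty+\cA_1(x)$. If each $\Re(\nu_j-\nu_k)$ is either zero or bounded away from zero for large $x$, then there are solutions $(X_j+o(1))\exp\int^x\nu_j$, where $X_j$ are unit eigenvectors of $\cA_\infty$. Here the two simple eigenvalues on $i\R$ stay on $i\R$ for large $x$, by the symmetry of the spectrum. The theorem thus applies and provides $Y_0$.

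Let $\mathcal N$ be the space of solutions with $y\in L^2$ near $+\infty$. By \eqref{loc1}, they satisfy $Y(x)\to0$. Hence $\mathcal N\oplus\C Y_0$ is orthogonal to $\mathcal N$ for the constant nondegenerate form $Y_1^*\cJ Y_2$. This gives $\dim\mathcal N+1\leq4-\dim\mathcal N$, that is, $\dim\mathcal N\leq1$.
\end{proof}

\subsection{An invariant cone}

A \emph{conjoined basis} is a real $2\times2$ matrix function $\Phi$ whose columns are linearly independent solutions of $Ly=0$, and such that $\Phi^T\Pi$ is symmetric, where $\Pi=a\Phi'+b\Phi$. No condition is imposed at infinity. We write $\delta=\det\Phi$. To a solution $y$ of \eqref{eig} we attach the functions
\[
w=\Phi^Tp-\Pi^Ty\in\C^2,\qquad D=\Im(w_1\bar w_2),
\]
which are continuous on all of $\R$. The next proposition is the main step of the proof.

\begin{prop}\label{cone}
Assume that $\delta$ does not vanish on $(-\infty,x_*)$, where $x_*\leq+\infty$, and let $\eps\in\{\pm1\}$ be the sign of $\lambda\delta$ there. Then \eqref{eig} has a nonzero solution $y$, square integrable near $-\infty$, such that on $(-\infty,x_*)$:
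\begin{enumerate}
\item[(a)] $\eps D$ is positive and increasing;
\item[(b)] the real function $i\lambda\,y^*Jy$ is nonpositive and not identically zero.
\end{enumerate}
The same holds on an interval $(x_*,+\infty)$, with $y$ square integrable near $+\infty$ and $\eps D$ positive and decreasing.
\end{prop}

\begin{proof}
The reflection $x\mapsto-x$ changes the signs of $b,p,\Pi,w$ and preserves $\delta$ and $D$. It is therefore enough to work on $(-\infty,x_*)$.

\smallskip
\noindent 1) \emph{Identities.} Let $y$ be any solution. Set
\[
z=\Phi^{-1}y,\qquad Z=-i\eps Jz,\qquad G=\Phi^Ta\Phi>0,\qquad h=|\lambda\delta|>0 .
\]
Since $p=a\Phi z'+\Pi z$ and $\Phi^T\Pi$ is symmetric, we have $w=Gz'$. Lagrange's identity gives $w'=-\Phi^TLy=-i\lambda\Phi^TJ\Phi z$, and $\Phi^TJ\Phi=\delta J$. Therefore
\[
w'=hZ,\qquad Z'=-i\eps JG^{-1}w .
\]
Define two real matrices and a real number by
\[
E=\Re(ww^*),\qquad M=\Re(Zw^*),\qquad N=\Im(Z_1\bar Z_2),
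\]
where real parts are taken entrywise. The matrix $ww^*=E-iDJ$ has rank at most one, so that
\begin{equation}\label{area}
E\geq0,\qquad D^2=\det E .
\end{equation}
We have $\Re(Z'w^*)=\Re\big(-i\eps JG^{-1}(E-iDJ)\big)=\eps D\,J^TG^{-1}J$. Also $Z^*JZ=2iN$, whence $N'=\Im(Z^*JZ')=\eps\Re(Z^*G^{-1}w)$. This gives
\begin{equation}\label{ids}
\begin{gathered}
E'=h(M+M^T),\qquad \eps N'=\tr(G^{-1}M),\\
M'=h\Re(ZZ^*)+\eps D\,J^TG^{-1}J .
\end{gathered}
\end{equation}
Finally, the definitions give directly
\begin{equation}\label{alg}
M_{12}-M_{21}=\eps\Im(z^*w)=\eps\Im(y^*p),\qquad i\lambda\,y^*Jy=-2h\,\eps N .
\end{equation}

\smallskip
\noindent 2) \emph{Invariance.} At each point, $(y,p)\mapsto(w,Z)$ is a linear isomorphism. Given $x_0<x_*$, consider the solution with $w(x_0)=Z(x_0)=(i\eps,1)$. At $x_0$ it has $E=M=I$ and $\eps D=\eps N=1$. By \eqref{ids}, $M$ remains symmetric.

For $x\geq x_0$, as long as $\eps D>0$, we have $M'\geq0$. Then $M\geq I$, so $E\geq I$, and $D^2\geq1$ by \eqref{area}. Hence $D$ cannot reach $0$. Consequently, on $[x_0,x_*)$,
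\begin{equation}\label{closed}
M=M^T\geq0,\qquad \eps D\geq0,\qquad \eps N\geq0 .
\end{equation}

\smallskip
\noindent 3) \emph{Passage to the limit.} We proceed as in the classical construction of monotone solutions of positive systems \cite[Ch.~XIV]{Hartman}. Normalize the solutions of Step 2 in the four dimensional space of solutions, and let $x_0\to-\infty$ along a sequence for which they converge. The limit $y$ is nonzero and satisfies \eqref{closed} on all of $(-\infty,x_*)$. By \eqref{alg} its flux vanishes, and
\[
|\lambda|\,|y^*Jy|=2h|N|\leq h|Z|^2\leq\tr M' .
\]
Since $M\geq0$, we obtain $|\lambda|\int_{-\infty}^x|y^*Jy|\leq\tr M(x)$. Summing \eqref{loc2} over unit intervals shows that $y$ is square integrable near $-\infty$. Assertion (b) follows from \eqref{alg}, \eqref{closed} and \eqref{loc2}.

To prove (a), note that $M(x)\geq\int_{x-1}^xh\Re(ZZ^*)$. If $\xi^TM(x)\xi=0$ for a real vector $\xi\neq0$, then $\xi^TZ=0$ on $[x-1,x]$. On this interval $Z$ is then a complex multiple of a real vector, so $N=0$ and $y^*Jy=0$. This contradicts \eqref{loc2}. Thus $M$ is positive definite everywhere, and so is $E'=2hM$. By \eqref{area}, $D^2$ is positive and increasing.
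\end{proof}

\begin{prop}\label{exclude}
Equation \eqref{eig} has no nonzero solution in $L^2(\R,\C^2)$ in each of the following cases:
\begin{enumerate}
\item[(i)] at least one end is open, and there is a conjoined basis for which $\delta$ does not vanish;
\item[(ii)] both ends are open, and there is a conjoined basis for which $\delta$ has exactly one zero, at which it changes sign.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y$ be such a solution. By \eqref{loc1}, $y\in H^1$ and $Y\to0$ at $\pm\infty$. At an open end, $y$ must be a multiple of the solution given by Proposition~\ref{cone}. Properties (a) and (b) are unchanged under multiplication by a nonzero complex number, so $y$ has them too.

If $z\in H^1$ has compact support, expanding the quadratic form gives
\begin{equation}\label{picone}
q(\Phi z)=\int\Big((z')^*\Phi^Ta\Phi z'+(z^*\Phi^T\Pi z)'\Big)\dd x\geq0 .
\end{equation}
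In case (i), it follows by density that $q\geq0$ on $H^1$. But $q(y)=\int i\lambda\,y^*Jy<0$ by (b), a contradiction.

In case (ii), let $x_*$ be the zero of $\delta$, and let $\eps$ be the sign of $\lambda\delta$ on its left. Property (a) on the left of $x_*$ gives $\eps D(x_*)>0$. Property (a) on the right gives $-\eps D(x_*)>0$. This is again a contradiction.
\end{proof}

\subsection{Conjoined bases and the Morse index}

The two lemmas below belong to classical Sturm--Morse theory; see \cite{Coppel}. We include proofs adapted to the whole line and to bounded coefficients.

\begin{lem}\label{zeros}
Let $\Phi$ be a conjoined basis, and let $k=\dim\ker\Phi(x_0)\geq1$. Then $x_0$ is an isolated zero of $\delta$, and $\delta$ changes sign at $x_0$ if $k=1$. Moreover, let $\Phi_j$ be conjoined bases with $(\Phi_j,\Pi_j)\to(\Phi,\Pi)$ locally uniformly. Then, for each $\eta>0$ and all large $j$,
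\[
\sum_{|x-x_0|<\eta}\dim\ker\Phi_j(x)\geq k .
\]
\end{lem}

\begin{proof}
We have $(\Pi+i\Phi)^*(\Pi+i\Phi)=\Pi^T\Pi+\Phi^T\Phi>0$. Hence the polynomial $t\mapsto\det(\Pi+t\Phi)(x_0)$ is not zero, and we can fix $t\in\R$ such that $T=\Pi+t\Phi$ is invertible near $x_0$. The matrix $S=\Phi T^{-1}$ is symmetric and Lipschitz, and its kernel has the same dimension as that of $\Phi$. Since $\Phi'=a^{-1}(T-(tI+b)\Phi)$,
\[
S'=a^{-1}-a^{-1}(tI+b)S-ST'T^{-1}.
\]
Thus, for $\xi\in\ker S(x_0)$,
\[
\xi^TS(x)\xi=\int_{x_0}^x\xi^Ta^{-1}\xi+O(|x-x_0|^2)|\xi|^2 .
\]
Decompose $S(x)$ in blocks along $\ker S(x_0)$ and its orthogonal complement. The off-diagonal blocks are $O(|x-x_0|)$, and the second diagonal block stays invertible. The Schur complement is therefore definite, with the sign of $x-x_0$.

It follows that $S(x)$ is invertible for $x\neq x_0$ close to $x_0$, and that its number of negative eigenvalues drops by $k$ across $x_0$. This proves the claims on $\delta=\det S\det T$. For small $\eta$ and large $j$, the matrix $\Phi_j(\Pi_j+t\Phi_j)^{-1}$ has the same signature as $S$ at $x_0\pm\eta$. So $k$ of its ordered eigenvalues vanish somewhere in between, which gives the last claim.
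\end{proof}

\begin{lem}\label{morse}
There is a conjoined basis with $\sum_{x\in\R}\dim\ker\Phi(x)\leq n(L)$.
\end{lem}

\begin{proof}
Let the columns of $\Phi_j$ form a basis of the real solutions of $Ly=0$ vanishing at $-j$, chosen so that their data $(y,p)$ at $0$ are orthonormal. Then $\Phi_j$ is a conjoined basis, and a subsequence converges locally uniformly to a conjoined basis $\Phi$. By Lemma~\ref{zeros}, it suffices to prove that $\sum_{x>-j}\dim\ker\Phi_j(x)\leq n(L)$.

Let $-j<x_1\leq\dots\leq x_m$ and $c_k\in\ker\Phi_j(x_k)$, where the real vectors $c_k$ attached to a same point are linearly independent. The functions $y_k=\mathbf 1_{[-j,x_k]}\Phi_jc_k$ belong to $H^1$ and are linearly independent. Integration by parts gives $q(y_k,y_l)=0$ for all $k,l$.

A combination of the $y_k$ which is $q$-orthogonal to $H^1$ is a compactly supported solution of $Ly=0$, so it vanishes. Hence there are real $\psi_l\in H^1$ such that $(q(y_k,\psi_l))_{k,l}$ is the identity matrix. The Gram matrix of $q$ on the functions $y_k-s\psi_k$ is $-2sI+O(s^2)$, which is negative definite for small $s>0$. Thus $m\leq n(L)$.
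\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

We first prove Theorem~\ref{core}. Suppose that $n(L)$ is smaller than the number of open ends, and take $\Phi$ from Lemma~\ref{morse}. If $\delta$ does not vanish, Proposition~\ref{exclude}(i) applies. Otherwise $n(L)=1$, both ends are open, and $\delta$ has exactly one zero, at which it changes sign by Lemma~\ref{zeros}. Then Proposition~\ref{exclude}(ii) applies. In both cases there is no nonzero solution in $L^2$.

In the setting of Theorem~\ref{main}, let $\cA_\infty$ be the matrix \eqref{system} for $V=0$. For $|\lambda|\geq\mu$ and $\lambda\neq0$, its eigenvalues are
\[
\pm\sqrt{|\lambda|+\mu}\qquad\text{and}\qquad\pm i\sqrt{|\lambda|-\mu}.
\]
The entries of $\cA-\cA_\infty$ are linear combinations of $V_1$, $\Re V_2$ and $\Im V_2$. By Lemma~\ref{open}, both ends are open under the assumptions of either part of the theorem. Since $n(L)\leq1$, Theorem~\ref{core} gives $\cE_\lambda=\{0\}$. \qed

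\section{Proof of Theorem \ref{sharp}}

We construct $L_\pm=-\Delta+W_\pm$, with $W_\pm-\mu$ real and compactly supported. The potentials $V_1,V_2$ are then defined by $W_\pm=\mu-V_1\mp V_2$. For $y=(u,iv)$, equation \eqref{eig} reads
\begin{equation}\label{uv}
L_+u=\lambda v,\qquad L_-v=\lambda u .
\end{equation}
If $u,v$ are real, satisfy the first equation, and $u$ does not vanish on the closure of a ball or bounded interval $B$, then for $\phi=uf$,
\begin{equation}\label{gs}
\int_B\big(|\nabla\phi|^2+W_+\phi^2\big)=\int_B\big(u^2|\nabla f|^2+\lambda uvf^2\big)+\int_{\partial B}u\,\partial_\nu u\,f^2 .
\end{equation}

\subsection{Morse index two in dimension one}

Fix a smooth, even, positive function $Q$, with $Q'<0$ on $(0,+\infty)$ and $Q(x)=e^{-\sqrt\mu|x|}$ for $|x|\geq1$. Set $W_-=Q''/Q$, so that $L_-Q=0$ and $L_-\geq0$. Let $\kappa=\sqrt{\mu+\lambda}$, and fix $t_0\in(0,1)$ such that
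\[
t_0\int_0^2Q<\int_2^{+\infty}Qe^{-\kappa x}.
\]
For small $\eta>0$, set $x_1=2$, $x_2=x_1-\eta^2$, $x_3=x_2-2\eta$ and $x_4=x_3-\eta^2$. Constants below do not depend on $\eta$.

We define a $C^1$, piecewise smooth function $u$ on $[0,+\infty)$, going from right to left. At each stage, $v$ is continued by solving $L_-v=\lambda u$.
\begin{itemize}
\item On $[x_1,+\infty)$, take $v=-u=e^{-\kappa x}$.
\item On $[x_2,x_1]$, choose $-1\leq u\leq-\eta$, with $u(x_2)=-\eta$ and $u'(x_2)=-1$.
\item On $[x_3,x_2]$, solve the system $-u''=\lambda v$, $L_-v=\lambda u$. Then $u'=-1+O(\eta)$ there, and $u(x_3)=\eta+O(\eta^2)$.
\item On $[x_4,x_3]$, choose $\eta/2\leq u\leq1$, with $u(x_4)=t_0$ and $u'(x_4)=0$.
\item On $[0,x_4]$, let $u$ be the sum of $t_0$ and of a nonnegative function in $C_c^\infty(0,1)$, such that $\int_0^{+\infty}Qu=0$. This is possible for small $\eta$, by the choice of $t_0$.
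\end{itemize}
The equation for $v$ gives $Q^2(v/Q)'(x)=\lambda\int_x^{+\infty}Qu$. This vanishes at $0$, so $v'(0)=0$. It is nonpositive for $x\geq0$, because $u$ changes sign exactly once. Hence $v\geq c>0$ on $[0,2]$.

Extend $u$ and $v$ evenly. Set $W_+=0$ for $x_3\leq|x|\leq x_2$, and $W_+=(u''+\lambda v)/u$ elsewhere. Then $W_+$ is bounded, it equals $\mu$ for $|x|>2$, and \eqref{uv} holds.

We claim that the quadratic form of $L_+$ is nonnegative on functions $\phi$ with $\phi(\pm2)=0$. The regions $|x|\geq x_1$ and $x_3\leq|x|\leq x_2$ contribute nonnegatively, since $W_+\geq0$ there. On the three remaining intervals we use \eqref{gs}, whose boundary terms are $O(\eta)\sup f^2$.

On $(x_2,x_1)$ we have $f(x_1)=0$, so $\sup f^2\leq\eta^2\int(f')^2\leq\int u^2(f')^2$. Moreover $\int|uv|f^2\leq C\eta^2\sup f^2$. The same bounds hold on $(-x_1,-x_2)$. On $(-x_3,x_3)$ we have $uv>0$, $\int uv\geq c$ and $\int u^{-2}\leq C$, so that
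\[
\sup f^2\leq2\inf f^2+2\Big(\int|f'|\Big)^2\leq C\int\big(u^2(f')^2+\lambda uvf^2\big).
\]
The three contributions are thus nonnegative for small $\eta$, which proves the claim.

It follows that $n(L)\leq2$. Since $\lambda$ is an eigenvalue, Theorem~\ref{main} forces $n(L)=2$. Finally, set
\[
\gamma=\frac{W_--W_+}{2Q^2},\qquad U=\mu-W_--\gamma Q^2 .
\]
Then $Q$ solves \eqref{profile} for $F(x,s)=U(x)+\gamma(x)s$, and the linearized operators are $L_\pm$. \qed

\subsection{Morse index zero in dimension $d\geq2$}

By scaling, we may fix the ratio $\mu/\lambda\in(0,1]$ and take $\lambda$ as small as we wish. Write $\check u(x)=u(-x)$. We shall construct $u$ and $W_+$ such that $L_+$ is positive definite and
\begin{equation}\label{refl}
W_+u=\Delta u-\lambda\check u .
\end{equation}
Then \eqref{uv} holds with $v=-\check u$ and $W_-=\check W_+$, and $L_-$ is positive definite too.

Let $\Gamma_m$ be the decaying fundamental solution of $-\Delta+m$, for $m>0$. It is positive and radial. For $|x|\geq1$, it is comparable to $|x|^{-(d-1)/2}e^{-\sqrt m|x|}$, and $|\nabla\Gamma_m|\leq C\Gamma_m$. Since $d\geq2$, it tends to $+\infty$ at the origin. Fix a unit vector $\omega$, and define
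\begin{align*}
\Psi_\lambda(x)={}&\tfrac{1-\eta}2\big(\Gamma_{1+\lambda}(x-\omega)+\Gamma_{1+\lambda}(x+\omega)\big)\\
&+\tfrac{1+\eta}2\big(\Gamma_{1-\lambda}(x-\omega)-\Gamma_{1-\lambda}(x+\omega)\big).
\end{align*}
The first term is even and the second is odd, so that
\begin{equation}\label{psi}
\Psi_\lambda=\Delta\Psi_\lambda-\lambda\check\Psi_\lambda\qquad\text{away from }\pm\omega .
\end{equation}
We have $\Psi_0(x)=\Gamma_1(x-\omega)-\eta\Gamma_1(x+\omega)$. Fix $\eta>0$ so small that $\Psi_0$ is positive and comparable to $\Gamma_1$ on $|x|\geq2$. Then fix $r\in(0,1/2)$ so small that $\pm\Psi_0>0$ on the boundary of $B_\pm=B(\pm\omega,r)$. This is where the singularity of $\Gamma_1$ is used.

\smallskip
\noindent 1) \emph{Outside the balls.} Let $\zeta$ be smooth and radial, with $0\leq\zeta\leq1$, $\zeta=0$ for $|x|\leq2$ and $\zeta=1$ for $|x|\geq3$. Outside $B_+\cup B_-$, set
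\[
u=(1-\zeta)\Psi_\lambda+\zeta\,\Big(\big(1-\zeta(\cdot/R)\big)\Psi_0+c\,\Gamma_{\mu+\lambda}\Big).
\]
We choose first $\lambda$ small, then $c>0$ small, then $R$ large. In particular $\pm u>0$ on $\partial B_\pm$, and $u>0$ for $|x|\geq2$. Equation \eqref{refl} holds with a positive $W_+$ in each of the following regions.
\begin{itemize}
\item For $|x|\leq2$, it holds with $W_+=1$, by \eqref{psi}.
\item For $2\leq|x|\leq3$, the function $u$ is close to $\Psi_0$ in $C^2$, so $W_+\geq1/2$.
\item For $3\leq|x|\leq2R$, we have $W_+u=\Psi_0-\lambda\check\Psi_0+c\mu\Gamma_{\mu+\lambda}>0$, because $\check\Psi_0\leq C\Psi_0$.
\item For $2R\leq|x|\leq3R$, we have $W_+u=c\mu\Gamma_{\mu+\lambda}+O(\Gamma_1)>0$, because $\mu+\lambda<1$.
\item For $|x|\geq3R$, we have $W_+=\mu$.
\end{itemize}
Thus $W_+$ is bounded below by a positive constant outside the two balls.

\smallskip
\noindent 2) \emph{Inside the balls.} Extend the function just defined to a smooth function $u_0$ on $\R^d$, with $\pm u_0>0$ on $\overline{B_\pm}$. Let $\chi\geq0$ be smooth, even, and positive exactly on $B_+\cup B_-$. For $T>0$, set $u=(1+T\chi)u_0$, and define $W_+$ in the balls by \eqref{refl}. Then $W_+-\mu\in C_c^\infty(\R^d)$ and $u\in H^2(\R^d)$.

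Let $B$ be one of the two balls. On $B$ we have $u^2\geq c_0$ and $\lambda uv\geq c_0(1+T\chi)$, with $c_0>0$ independent of $T$. The boundary values of $u\,\partial_\nu u$ do not depend on $T$ either. The trace map $H^1(B)\to L^2(\partial B)$ is compact and $\chi>0$ in $B$. So, for every $\theta>0$, there is $C_\theta$ such that
\[
\int_{\partial B}f^2\leq\theta\|f\|_{H^1(B)}^2+C_\theta\int_B\chi f^2 .
\]
Indeed, a normalized sequence of counterexamples would converge weakly to $0$ in $H^1(B)$ while its traces would not converge to $0$. Taking $\theta$ small and then $T$ large, the right-hand side of \eqref{gs} is at least $\frac{c_0}2\|f\|^2_{H^1(B)}$. Together with Step 1, this shows that $L_+$ is positive definite. \qed

\section{Proof of Theorem \ref{waves}}

We view $Q$ as $\R^2$-valued. It solves the Euler--Lagrange equation of
\[
\ell(u,\xi)=e(u,\xi)+\frac\mu2|u|^2+\frac c2\,u\cdot J\xi .
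\]
This is a smooth, autonomous, rotation invariant ODE, which expresses $Q''$ in terms of $(Q,Q')$. The operator $L$ is of the form \eqref{SL}, where $a,b,W$ are the second derivatives of $\ell$ at $(Q,Q')$.

Suppose first that $Q(\cdot+T)=e^{\theta J}Q$ for some $T>0$ and $\theta\in\R$. The unitary map $y\mapsto e^{-\theta J}y(\cdot+T)$ preserves the finite dimensional space of $L^2$ solutions of \eqref{eig}, for any $\lambda\in\C$. An eigenvector of this map would have periodic modulus, so the space is $\{0\}$. From now on we exclude this case, which we call periodic.

\subsection{The profile}

Let $P=\nabla_\xi\ell(Q,Q')$. The quantities
\[
j=JQ\cdot P,\qquad H=Q'\cdot P-\ell(Q,Q')
\]
are constant. The columns of $\Phi=(Q',JQ)$ solve $Ly=0$, and they are linearly independent since $Q$ is not periodic. We have $\Pi=(P',JP)$, and the symmetry of $\Phi^T\Pi$ is the identity $j'=0$. Thus $\Phi$ is a conjoined basis, with
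\[
\delta=Q\cdot Q' .
\]
If $\Phi$ vanished at a point, then $Q\equiv0$ by uniqueness. By Lemma~\ref{zeros}, the zeros of $\delta$ are therefore isolated, and $\delta$ changes sign at each of them.

\begin{lem}\label{shape}
The function $\delta$ has at most one zero. Hence $A=|Q|$ has limits $A_\pm$ at $\pm\infty$. If $\delta$ has a zero, then $A_+=A_-$.
\end{lem}

\begin{proof}
Where $Q\neq0$, write $Q=e^{\Theta J}(A,0)$ and $Q'=e^{\Theta J}(s,t)$, so that $s=A'$ and $t=A\Theta'$. With $\tilde\ell(A,s,t)=\ell((A,0),(s,t))$,
\[
j=A\tilde\ell_t,\qquad H=s\tilde\ell_s+t\tilde\ell_t-\tilde\ell .
\]
By uniform convexity, the first relation determines $t$ as a smooth function $\tau(A,s)$. The second becomes $H=K(A,s)$, where
\[
\partial_sK=s\,\big(\tilde\ell_{ss}-\tilde\ell_{st}^{\,2}/\tilde\ell_{tt}\big)
\]
has the sign of $s$. This has two consequences.

First, $A$ and the sign of $s$ determine $(Q,Q')$ up to a rotation. Since $Q$ is not periodic, $A$ cannot take the same value at two points where $\delta$ has the same nonzero sign.

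Second, call a maximal interval on which $\delta\neq0$ a branch. At every value taken by $A$ on a branch, $K(A,0)<H$. If $A_0>0$ is the limit of $A$ at a finite or infinite endpoint of a branch, then $s\to0$ along a sequence, so $K(A_0,0)=H$. Hence a limit of $A$ at an endpoint of a branch is never a value taken on a branch.

Suppose that $x_1<x_2$ are consecutive zeros of $\delta$. On the two adjacent branches, $A$ has the monotonicity opposite to the one it has on $(x_1,x_2)$. By the second observation, on each of them $A$ takes all values strictly between $A(x_1)$ and $A(x_2)$. This contradicts the first observation. Finally, if $\delta$ has one zero $x_0$, then $A$ has an extremum at $x_0$. Neither of $A_\pm$ can lie strictly between $A(x_0)$ and the other, so $A_+=A_-$.
\end{proof}

\subsection{Behavior near $x=\pm\infty$ of the coefficients}

We work near $+\infty$, the other end being identical.

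The function $\Theta'=\tau(A,s)/A$ is a smooth function of $(A,s)$ for $A$ near $A_+$. This is clear if $A_+>0$. If $A_+=0$, then $j=0$, so $\tau$ is defined by $\tilde\ell_t=0$ and is smooth across $A=0$. Moreover $\tau(0,s)=0$, since $\ell(0,\cdot)$ is radial.

The Euler--Lagrange equation now gives $s'=f(A,s)$ with $f$ smooth. Since $s$ does not vanish near $+\infty$, the function $r=s'/s$ solves the Riccati equation
\[
r'=\partial_Af+r\,\partial_sf-r^2
\]
on a half line, with bounded coefficients. A large value of $|r|$ would produce blow-up within distance one, so $r$ is bounded near $+\infty$. As $s=A'$ is integrable, so is $s'$. Thus $(A,s)$ has bounded variation and tends to $(A_+,0)$.

Extend $\Theta$ smoothly from neighborhoods of $\pm\infty$ to $\R$, and conjugate $L$ by $e^{\Theta J}$. This preserves the forms of \eqref{eig} and \eqref{SL}, the spaces $L^2$ and $H^2$, and the openness of the ends. Near $+\infty$, the new coefficients are smooth functions of $(A,s)$. They therefore have bounded variation, and converge to constant matrices $a_\infty,b_\infty,W_\infty$. By \eqref{picone}, $q\geq0$ on functions supported near $+\infty$, so the limit operator is nonnegative.

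Write $b_\infty-b_\infty^T=\rho J$ with $\rho\in\R$. The symbol of the limit operator is $k^2a_\infty+W_\infty-i\rho kJ\geq0$. The eigenvalues of $\cA_\infty$ are the numbers $ik$, where $k$ is a root of the quartic
\[
\chi_\lambda(k)=\det(k^2a_\infty+W_\infty)-(\lambda+\rho k)^2 .
\]
Let $\Sigma_+$ be the set of $\lambda\in\C$ for which $\chi_\lambda$ has a real root. Since $\chi_0\geq0$ on $\R$, we have $\Sigma_+\subset\R$. Define $\Sigma_-$ in the same way at $-\infty$.

\begin{lem}\label{ends}
For each choice of sign, the end $\pm\infty$ is open for all $\lambda\in\Sigma_\pm\setminus\{0\}$. If $A_+=A_-$, then $\Sigma_+=\Sigma_-$.
\end{lem}

\begin{proof}
1) Suppose that $A_+>0$. In the rotating frame, the solution $JQ$ of $Ly=0$ becomes $(0,A)$. Its momentum $p$ is bounded, and $p'\to W_\infty(0,A_+)$. This limit must vanish, so $\det W_\infty=0$. Hence
\[
\chi_\lambda(k)=(\det a_\infty)k^4+c_2k^2-2\rho\lambda k-\lambda^2,
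\]
where $c_2\geq0$ because $\chi_0\geq0$. For real $\lambda\neq0$, this polynomial is strictly convex and negative at $0$. It has exactly two real roots, both simple. Thus $\Sigma_+=\R$, and Lemma~\ref{open}(ii) applies.

\smallskip
\noindent 2) Suppose that $A_+=0$. The limit operator is conjugate, by a rotation of angle linear in $x$, to the linearization $L_0$ at the zero solution. Its coefficients commute with $J$, so $a_\infty=a_0I$ and $W_\infty=w_0I$. Then
\[
\chi_\lambda(k)=(a_0k^2-\rho k+w_0-\lambda)(a_0k^2+\rho k+w_0+\lambda).
\]
Thus $\Sigma_+=\{\lambda\in\R:|\lambda|\geq m\}$, where $m=w_0-\rho^2/(4a_0)\geq0$. The number $m$ is the bottom of the spectrum of $L_0$, so it does not depend on the end.

If $|\lambda|>m$, there are exactly two real roots, both simple, and Lemma~\ref{open}(ii) applies. If $|\lambda|=m>0$, there is one double real root and there are two nonreal roots. In that case $L_0\geq m>0$, so zero is a hyperbolic equilibrium of the Euler--Lagrange equation. Then $(Q,Q')\to0$ exponentially fast, the coefficients converge exponentially fast, and Lemma~\ref{open}(i) applies.
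\end{proof}

\subsection{End of the proof of Theorem \ref{waves}}

A differential operator on $\R$ whose coefficients have limits at $\pm\infty$, and whose leading coefficient is uniformly invertible, is Fredholm if and only if its two limit symbols are invertible at every real frequency; see \cite[Ch.~3]{KP}. Hence $\sigma_e(\cH)=\Sigma_+\cup\Sigma_-$.

Let $\lambda\neq0$ belong to this set. By Lemma~\ref{ends}, at least one end is open. If $\delta$ does not vanish, Proposition~\ref{exclude}(i) gives $\cE_\lambda=\{0\}$. Otherwise, by Lemma~\ref{shape}, $\delta$ has exactly one zero, at which it changes sign, and $A_+=A_-$. Both ends are then open by Lemma~\ref{ends}, and Proposition~\ref{exclude}(ii) gives $\cE_\lambda=\{0\}$. \qed

\end{document}
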